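\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}
\title[Hertling's conjecture and Euler--MacLaurin summation]{Hertling's variance conjecture and Euler--MacLaurin summation on Newton polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S25, 32S35, 11B68, 65B15}
\keywords{Spectrum of a singularity, Newton polyhedra, Bernoulli polynomials}

\begin{abstract}
Hertling conjectured that the variance of the spectrum of an isolated hypersurface singularity is at most one twelfth of its width. We show that this is false in $n$ variables for every $n\geq4$, and that it is true for Newton non-degenerate singularities in three variables. The counterexamples are Newton non-degenerate, so that in this class the conjecture holds exactly when $n\leq3$. We also disprove Dimca's conjecture on the spectrum at infinity of a tame polynomial. All these results follow from a formula for the variance, which is obtained by expanding in Bernoulli polynomials the periodization of $e^{-s\nu}$, where $\nu$ is the Newton function.
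\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to disprove a conjecture of C.~Hertling on the spectrum of a singularity, and to find the dimensions in which it holds for Newton non-degenerate singularities. Our tool is a weighted Euler--MacLaurin formula. We begin with the case that suggested the conjecture.

By a \emph{germ} we mean a holomorphic germ $f:(\C^n,0)\to(\C,0)$ with an isolated critical point, of Milnor number $\mu\geq1$. Its spectrum, introduced by Steenbrink \cite{St77}, consists of rational numbers $0<\alpha_1\leq\dots\leq\alpha_\mu<n$, symmetric about $n/2$. We set
\[
S(f)=\sum_{i=1}^{\mu}\Big(\alpha_i-\frac n2\Big)^2,
\]
so that $S(f)/\mu$ is the variance. In one variable, $z^a$ has spectrum $1/a,\dots,(a-1)/a$, and $S(z^a)=(a-1)(1-2/a)/12$. This identity extends as follows.

\begin{theorem}[Hertling 2000 \cite{He}]\label{qh}
If $f$ is semi-quasi-homogeneous, then $S(f)=\mu(\alpha_\mu-\alpha_1)/12$.
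\end{theorem}

In the same paper Hertling conjectured that every germ satisfies
\begin{equation}\label{H}
S(f)\leq\frac{\mu(\alpha_\mu-\alpha_1)}{12}.
\end{equation}
A tame polynomial $f:\C^n\to\C$ has a spectrum at infinity, for which we use the same notation, $\mu$ being now the sum of all the Milnor numbers. Dimca \cite{Di} (see also \cite{Br1}) conjectured that in this case
\begin{equation}\label{Dim}
S(f)\geq\frac{\mu(\alpha_\mu-\alpha_1)}{12}.
\end{equation}

Our statements require some terminology on Newton polyhedra. We write $e_1,\dots,e_n$ for the standard basis, $\one=(1,\dots,1)$, and $\R_+^J$ for the cone spanned by the $e_j$ with $j\in J\subseteq\{1,\dots,n\}$.

\begin{definition}
Assume that $f$ contains a pure power of each variable. If $f$ is a germ, let $\Gamma$ be the union of the compact faces of its Newton polyhedron $\operatorname{conv}(\operatorname{supp}f)+\R^n_+$. If $f$ is a polynomial considered at infinity, let $\Gamma$ be the union of the faces of $\operatorname{conv}(\{0\}\cup\operatorname{supp}f)$ that avoid $0$. The Newton function $\nu$ is the function on $\R_+^n$ which is homogeneous of degree one and equals $1$ on $\Gamma$. We call $f$ non-degenerate if, for every face in $\Gamma$, the part of $f$ supported on this face has no critical points in $(\C\setminus\{0\})^n$.
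\end{definition}

The Newton function is concave for germs and convex for polynomials. Non-degenerate polynomials are tame. For germs the assumption on pure powers is harmless, since adding high powers of the variables with generic coefficients affects neither the spectrum nor the condition on the faces.

\begin{definition}\label{defD}
Let $\nu$ be continuous on $\R_+^n$, positive outside $0$, and linear on the cones of a rational fan that subdivides $\R_+^n$. For a rational cone $\sigma$ set
\[
V(\sigma)=\int_\sigma e^{-\nu},\qquad V(\{0\})=1,
\]
where the measure gives covolume one to the lattice of integer points in the span of $\sigma$. A wall of $\R^J_+$ is a cone $\tau\subset\R_+^J$ of the fan, of dimension $|J|-1$, which is not in the relative boundary of $\R_+^J$. Let $k_\tau\in\Z^J$ be a primitive normal to $\tau$, and let $w_\pm\in\R^J$ be the gradients of $\nu|_{\R^J_+}$ on the sides $\pm k_\tau\cdot x>0$ of $\tau$. Define $\kappa_\tau$, $K_J$ and $h$ by
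\[
w_--w_+=\kappa_\tau k_\tau,\qquad K_J=\sum_{\tau\text{ wall of }\R_+^J}\kappa_\tau V(\tau),\qquad h(x)=\sum_{j=1}^n\partial_j\nu(x)-\nu(\one),
\]
where $\partial_j$ is the right derivative. Finally, set
\[
\mu(\nu)=\sum_J(-1)^{n-|J|}V(\R_+^J),\qquad
D(\nu)=\sum_J(-1)^{n-|J|}\bigg(\int_{\R_+^J}h\,e^{-\nu}+K_J\bigg).
\]
The term $J=\emptyset$ in the last sum is $(-1)^nh(0)$.
\end{definition}

These numbers do not change when the fan is refined. If $\nu$ is concave, then $\kappa_\tau\geq0$. Everything in this paper rests on the next identity.

\begin{theorem}\label{formula}
Let $f$ be a non-degenerate germ or polynomial with Newton function $\nu$. Then $\mu=\mu(\nu)$ and
\[
S(f)=\frac{\mu\,(n-2\nu(\one))}{12}-\frac{D(\nu)}6 .
\]
For a germ, $n-2\nu(\one)=\alpha_\mu-\alpha_1$, so that \eqref{H} is equivalent to $D(\nu)\geq0$.
\end{theorem}

The equality $\mu=\mu(\nu)$ is Kouchnirenko's theorem \cite{Ko}. A first consequence of the formula is that \eqref{H} holds for all large dilates of a Newton polyhedron.

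\begin{corollary}\label{dilate}
If $f$ is a non-degenerate germ, then $f(z_1^d,\dots,z_n^d)$ satisfies \eqref{H} for every sufficiently large integer $d$.
\end{corollary}

However, the terms of $D(\nu)$ alternate in sign, and the small ones may prevail when the large ones cancel. This happens for
\begin{equation}\label{fN}
f_N=F+z_3^N+z_4^N,\qquad F=z_1^7+z_2^7+z_1^3z_2z_4^3+z_2^5z_3z_4+z_1z_3^6 .
\end{equation}

\begin{theorem}\label{local}
For every $N\geq8$ the germ $f_N$ is non-degenerate, with $\mu=90N+666$, $\alpha_1=4/7$, $\alpha_\mu=24/7$, and
\[
S(f_N)=\frac{\mu(\alpha_\mu-\alpha_1)}{12}+\frac1{13}\Big(\frac17-\frac1N\Big).
\]
Hertling's conjecture \eqref{H} fails for non-degenerate germs in every dimension $n\geq4$.
\end{theorem}

For instance, $f_8$ has $\mu=1386$ and $S(f_8)=330+1/728$, while the conjectured bound is $330$. The same family, with smaller exponents, settles the problem at infinity.

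\begin{theorem}\label{global}
For $2\leq N\leq6$ the polynomial $f_N$ is non-degenerate at infinity and violates \eqref{Dim}. Dimca's conjecture fails in every dimension $n\geq4$.
\end{theorem}

Among non-degenerate germs, four variables are necessary.

\begin{theorem}\label{three}
Every non-degenerate germ in three variables satisfies \eqref{H}.
\end{theorem}

We do not decide \eqref{H} for degenerate germs in three variables, nor \eqref{Dim} for $n=3$.

Let us compare these statements with earlier work. Hertling obtained Theorem \ref{qh} from the theory of Frobenius manifolds, and Dimca \cite{Di} found an elementary proof. M.~Saito \cite{Sa00} proved \eqref{H} for irreducible plane curves. Br\'elivet proved \eqref{H} and \eqref{Dim} in the non-degenerate case with $n=2$ in \cite{Br1}, by computing the variance from the Newton polygon, and then \eqref{H} for all plane curves in \cite{Br2}. Theorem \ref{formula} may be seen as an extension of his computation to all dimensions. We are not aware of an earlier counterexample, or of an earlier proof of Theorem \ref{three}. Br\'elivet and Hertling \cite{BH} extended \eqref{H} to a conjecture on the signs of all the Bernoulli moments of the spectrum. Theorem \ref{local} disproves the strong form of this conjecture, and leaves the weak form untouched.

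For Laurent polynomials, where the fan is complete, a formula for the variance was given by Douai \cite{Do}. It is a form of the Libgober--Wood identity \cite{LW}; see also Batyrev and Schaller \cite{BS}. In that setting there are no coordinate faces, hence none of the alternating terms that produce our examples. Corollary \ref{dilate} is similar in spirit to the results of Kerner and N\'emethi \cite{KN} on Durfee's inequality.

Our method comes from the paper \cite{BCGGM} by Brandolini, Colzani, Gariboldi, Gigante and Monguzzi. They expand the periodization of a function supported on a simplex in multivariate Bernoulli polynomials, sorting the frequencies according to the faces to which they are orthogonal, and they use solid angle weights in order to add the expansions of adjacent simplices. We do the same with $e^{-s\nu}$ on the cones of a fan. Since $\nu$ is continuous, in the sum only the frequencies orthogonal to a wall survive at second order, and each wall contributes a single Bernoulli polynomial.

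Section \ref{s2} fixes the notation for Bernoulli polynomials and recalls the proof of Theorem \ref{qh}. Section \ref{s3} contains the estimate of the Fourier transform. Theorem \ref{formula} and Corollary \ref{dilate} are proved in Section \ref{s4}, the counterexamples are in Section \ref{s5}, and the case of three variables is in Section \ref{s6}. The results on the spectrum that we quote are stated in Appendix A. Appendix B checks Theorem \ref{local} by a different computation.

\section{Bernoulli polynomials and a theorem of Hertling}\label{s2}

Let $B_j$ be the functions of period one defined, for $0\leq y<1$ and $0<a<2\pi$, by
\begin{equation}\label{gen}
\sum_{m=0}^{\infty}e^{-a(y+m)}=\frac{e^{-ay}}{1-e^{-a}}=\sum_{j=0}^\infty(-1)^jB_j(y)\,a^{j-1}.
\end{equation}
Away from the integers this is the normalization of \cite{BCGGM}. One has $|B_j|\leq c(2\pi)^{-j}$ and, on $[0,1]$,
\begin{equation}\label{B2}
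B_2(y)=\frac{y^2-y}{2}+\frac1{12}=\sum_{j\neq0}\frac{e^{2\pi ijy}}{4\pi^2j^2}.
\end{equation}
The variance is read from the expansion
\begin{equation}\label{moments}
\sum_{i=1}^\mu e^{-s(\alpha_i-n/2)}=\mu+\frac{S(f)}2s^2+O(s^3),\qquad s\to0+.
\end{equation}
The following argument, which is Dimca's, is the simplest instance of this.

\begin{proof}[Proof of Theorem \ref{qh}]
Let $w_1,\dots,w_n$ be the weights of $f$. By Lemma \ref{known}$(ii)$, the left-hand side of \eqref{moments} equals
\[
\prod_{j=1}^n\frac{\sinh((1-w_j)s/2)}{\sinh(w_js/2)}=\mu\prod_{j=1}^n\Big(1+\frac{1-2w_j}{24}s^2+O(s^4)\Big),
\]
and $\alpha_1=\sum w_j$. Hence $S(f)=\mu(n-2\alpha_1)/12$.
\end{proof}

\section{The Fourier transform of a piecewise exponential function}\label{s3}

In this section $d\geq1$, and $\nu$ is a continuous function on the whole of $\R^d$, positive outside $0$ and linear on the cones of a complete rational simplicial fan. The walls are the cones $\tau$ of dimension $d-1$, and $k_\tau$, $\kappa_\tau$, $V(\tau)$ are as in Definition \ref{defD}. We put $E_s=e^{-s\nu}$ and $\widehat{E_s}(k)=\int_{\R^d}E_s(x)e^{-2\pi ik\cdot x}dx$.

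\begin{lemma}\label{fourier}
We have $\widehat{E_s}(0)=V(\R^d)s^{-d}$. For each fixed $k\in\Z^d\setminus\{0\}$, as $s\to0+$,
\[
\widehat{E_s}(k)=-s^{2-d}\sum_{\tau\perp k}\frac{|k_\tau|^2}{4\pi^2|k|^2}\,\kappa_\tau V(\tau)+O(s^{3-d}).
\]
\end{lemma}

\begin{proof}
The first statement follows by homogeneity. The function $E_s$ is continuous, and the normal derivative of $\nu$ drops by $\kappa_\tau|k_\tau|$ across $\tau$. Hence, in the sense of distributions,
\begin{equation}\label{lap}
\Delta E_s=s^2|\nabla\nu|^2E_s+s\sum_\tau\kappa_\tau|k_\tau|E_s\,\delta_\tau,
\end{equation}
where $\delta_\tau$ is the Euclidean surface measure on $\tau$. If a cone of the fan is spanned by $v_1,\dots,v_\ell$, the integral of $E_s(x)e^{-2\pi ik\cdot x}$ over it is a constant multiple of
\[
\prod_{j=1}^\ell\big(s\nu(v_j)+2\pi ik\cdot v_j\big)^{-1}.
\]
This is $O(s^{1-\ell})$ unless $k$ is orthogonal to the cone. Since $\nabla\nu$ is constant on each $d$-dimensional cone, the first term in \eqref{lap} has Fourier transform $O(s^{3-d})$ at $k$, and so have the terms with $\tau$ not orthogonal to $k$. If $\tau\perp k$, the transform of $E_s\delta_\tau$ at $k$ is $|k_\tau|V(\tau)s^{1-d}$, because the lattice $\Z^d\cap k_\tau^\perp$ has covolume $|k_\tau|$. It remains to divide by $-4\pi^2|k|^2$.
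\end{proof}

\section{Expansion in Bernoulli polynomials and the variance}\label{s4}

\begin{lemma}\label{period}
With the notation of Section \ref{s3}, uniformly in $x\in\R^d$ as $s\to0+$,
\[
\sum_{m\in\Z^d}e^{-s\nu(x+m)}=V(\R^d)s^{-d}-s^{2-d}\sum_\tau\kappa_\tau V(\tau)B_2(k_\tau\cdot x)+O(s^{3-d}).
\]
\end{lemma}

\begin{proof}
Call $H(x,s)$ the left-hand side. Let $\sigma$ be a cone of the fan spanned by integer vectors $v_1,\dots,v_d$, let $L$ be the lattice they generate, and let $y_1,\dots,y_d$ be the coordinates in this basis. By \eqref{gen}, for small $s$,
\[
\sum_{m:\,x+m\in\sigma}e^{-s\nu(x+m)}=\sum_{j_1,\dots,j_d\geq0}\ \sum_{m\in\Z^d/L}\ \prod_{i=1}^d(-1)^{j_i}\big(s\nu(v_i)\big)^{j_i-1}B_{j_i}\big(y_i(x+m)\big).
\]
For almost every $x$ the sum of these expressions over $\sigma$ is $H(x,s)$. Hence there are bounded periodic functions $H_0,H_1,H_2$ such that
\[
s^dH(\cdot,s)=H_0+sH_1+s^2H_2+O(s^3)\quad\text{in }L^\infty(\R^d/\Z^d).
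\]
Now $H(\cdot,s)$ is continuous, and the continuous functions form a closed subspace of $L^\infty$. Thus $H_0$, then $H_1$, then $H_2$ have continuous representatives, and with these the estimate holds at every point.

The Fourier coefficients of $H(\cdot,s)$ are the numbers $\widehat{E_s}(k)$. The integer vectors orthogonal to $\tau$ are the multiples of $k_\tau$. Lemma \ref{fourier} and \eqref{B2} therefore give $H_0=V(\R^d)$, $H_1=0$ and $H_2(x)=-\sum_\tau\kappa_\tau V(\tau)B_2(k_\tau\cdot x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
We may assume that the fan is simplicial. For $m\in\Z^n\cap\R_+^J$ let $\omega_J(m)=2^{-\#\{j\in J:\,m_j=0\}}$ be the solid angle of $\R^J_+$ at $m$, and set
\[
\Sigma_J(s)=\sum_{m\in\Z^n\cap\R_+^J}\omega_J(m)e^{-s\nu(m)},\quad V_J=V(\R^J_+),\quad C_J=\sum_{j\in J}\int_{\R_+^{J\setminus\{j\}}}\partial_j\nu\,e^{-\nu}.
\]
Extend $\nu$ from $\R_+^J$ to $\R^J$ as an even function of each variable. On the new walls in $x_j=0$ one has $\kappa=-2\partial_j\nu$. Lemma \ref{period} at $x=0$, divided by $2^{|J|}$, gives the weighted Euler--MacLaurin formula
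\begin{equation}\label{EM}
s^{|J|}\Sigma_J(s)=V_J+\frac{C_J-K_J}{12}s^2+O(s^3).
\end{equation}
It holds trivially for $J=\emptyset$.

The unweighted sum over $\Z^n\cap\R^I_+$ equals $\sum_{J\subseteq I}2^{|J|-|I|}\Sigma_J(s)$. Inserting this in Lemma \ref{known}$(iii)$ with $t=e^{-s}$, we obtain
\[
\sum_{i}e^{-s(\alpha_i-n/2)}=\sum_J\Big(2\sinh\frac s2\Big)^{|J|}\Big(-\cosh\frac s2\Big)^{n-|J|}\Sigma_J(s).
\]
By \eqref{moments} and \eqref{EM}, $\mu=\mu(\nu)$ and
\begin{equation}\label{raw}
S(f)=\frac{n\mu}{12}+\frac16\sum_J(-1)^{n-|J|}\big((n-|J|)V_J+C_J-K_J\big).
\end{equation}
If $j\in J$, then $\int_{\R_+^J}\partial_j\nu\,e^{-\nu}=V_{J\setminus\{j\}}$. If $j\notin J$, the same integral is one of the terms of $C_{J\cup\{j\}}$. Therefore
\[
\sum_J(-1)^{n-|J|}\int_{\R_+^J}\big(h+\nu(\one)\big)e^{-\nu}=-\sum_J(-1)^{n-|J|}\big((n-|J|)V_J+C_J\big),
\]
and the sum in \eqref{raw} equals $-D(\nu)-\mu\,\nu(\one)$. The last statement follows from Lemma \ref{known}$(i)$ and $(iv)$.
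\end{proof}

\begin{proof}[Proof of Corollary \ref{dilate}]
The new germ is non-degenerate, with Newton function $\nu/d$, and
\[
D(\nu/d)=d^{n-1}\int_{\R^n_+}he^{-\nu}+d^{n-2}\bigg(K_{\{1,\dots,n\}}-\sum_{|J|=n-1}\int_{\R_+^J}he^{-\nu}\bigg)+O(d^{n-3}).
\]
By concavity $h\geq0$ inside each $n$-dimensional cone. If $h>0$ in one of them, the first term is positive. Otherwise $h$ also vanishes almost everywhere on the facets of $\R^n_+$, and the second term is positive unless $\nu$ is linear. If $\nu$ is linear, $D(\nu/d)=0$.
\end{proof}

\section{Proofs of Theorems \ref{local} and \ref{global}}\label{s5}

\subsection{The fan}
It is convenient to let the last two exponents in \eqref{fN} vary independently. For $M,N>0$ put $Z=Me_3$, $U=Ne_4$ and
\[
X=7e_1,\quad Y=7e_2,\quad P=(3,1,0,3),\quad Q=(0,5,1,1),\quad R=(1,0,6,0).
\]
The last five vectors are the exponents of $F$. They span $\R^4$ and satisfy
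\begin{equation}\label{rel}
2P+R+4Y=6Q+X,\qquad 2P+Q+R=7\cdot\one.
\end{equation}
Let $a=1/7-1/N$ and $b=1/7-1/M$, and consider the six cones of Table \ref{tab}.

\begin{table}[h]
\begin{tabular}{|l|l|r|}\hline
generators & linear form $\ell$ & volume\\\hline\hline
$X,Y,P,Q,R$ & $0$ & $147$\\
$U,P,Q,R$ & $a\big(x_4-(12x_1+3x_2-2x_3)/13\big)$ & $91$\\
$U,X,P,R$ & $a(x_4-3x_2)$ & $42$\\
$U,Y,P,Q$ & $a(x_4-x_1-x_3)$ & $21$\\
$U,Q,R,Z$ & $a(x_4-x_2/5)+b(x_3-6x_1-x_2/5)$ & $35$\\
$Y,Q,R,Z$ & $b(x_3-6x_1-x_4)$ & $7$\\\hline
\end{tabular}
\medskip
\caption{The cones, and the normalized volumes of their sections by the hyperplane $\one\cdot x=7$.}\label{tab}
\end{table}

Suppose that $0<2a<13b$. Substitution shows that in each row the form $\one\cdot x/7-\ell(x)$ equals $1$ at the listed generators and exceeds $1$ at the others among the seven vectors. Hence these are the cones over six facets of the Newton polyhedron generated by the seven vectors. The volumes add up to $7^3$, so the cones form a fan that covers $\R^4_+$.

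For all $M,N>0$ define $\nu_{M,N}(x)=\one\cdot x/7-\ell(x)$ on each cone. This function is continuous, since continuity is a linear condition on $(a,b)$, and it equals $1$ at the seven vectors. It is concave if $0\leq2a\leq13b$ and convex if $0\geq2a\geq13b$. When these inequalities are strict, the six cones are exactly its domains of linearity. By \eqref{rel}, $\nu_{M,N}(\one)=4/7$.

\begin{lemma}\label{compute}
For all $M,N>0$,
\[
\mu(\nu_{M,N})=1296+90(N-7),\qquad D(\nu_{M,N})=\frac6{13}\Big(\frac1N-\frac17\Big).
\]
\end{lemma}

\begin{proof}
Both sides are rational functions of $M$ and $N$, so we may assume that $M\geq9$ is an integer. Write $\nu=\nu_{M,N}$, and denote by a bar the projection that forgets $x_4$. The four cones that contain $U$ project onto a fan covering $\R^3_+$, and their union is $\{x_4\geq\rho(\bar x)\}$, where $\rho\geq0$ is given on the four projections by
\begin{equation}\label{rho}
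(12x_1+3x_2-2x_3)/13,\qquad3x_2,\qquad x_1+x_3,\qquad x_2/5 .
\end{equation}
On this union $\nu(x)=\bar\nu(\bar x)+(x_4-\rho(\bar x))/N$, with $\bar\nu$ independent of $N$. Outside it $\nu$ does not depend on $N$.

Each term of $D(\nu)$ belongs to a cone $\sigma$ of the fan, and is, up to sign, the product of $V(\sigma)$ with either $\kappa_\sigma$ or the value of $h$ inside $\sigma$. The second factor is affine in $1/N$. The first is $NV(\bar\sigma)$, computed with $\bar\nu$, if $U\in\sigma$, and is independent of $N$ otherwise. Since $\bar\nu(\one)=4/7$, it follows that
\[
\mu(\nu)=N\mu(\bar\nu)+c_0,\qquad D(\nu)=ND(\bar\nu)+c_1+\frac{c_2}N,
\]
where only the cones that do not contain $U$ contribute to $c_2$.

\emph{The coefficients of $N$.} Since $M\geq9$, the function $\nu$ is concave for all $N\geq7$. Letting $N\to\infty$ we see that $\bar\nu$ is concave. It is therefore the Newton function of a generic linear combination of
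\[
z_1^3z_2,\quad z_2^5z_3,\quad z_1z_3^6,\quad z_1^7,\quad z_2^7,\quad z_3^M .
\]
The first three monomials define an isolated singularity with weights $(25,16,11)/91$ and Milnor number $90$, and the others have weighted degree greater than one. By Theorems \ref{qh} and \ref{formula}, $\mu(\bar\nu)=90$ and $D(\bar\nu)=0$.

\emph{The value at $N=7$.} A generic linear combination of $z_4^7$ and the monomials of $F$ defines a smooth projective surface. Indeed, by Bertini's theorem it suffices to consider the base point $[0:0:1:0]$, where the derivative in $z_1$ is not zero. Thus $\nu_{M,7}$ is the Newton function of a non-degenerate semi-quasi-homogeneous germ with all weights $1/7$. Hence $\mu(\nu_{M,7})=6^4$ and $D(\nu_{M,7})=0$.

\emph{The coefficient $c_2$.} The coefficient of $1/N$ in $\nu$ is $\varphi(x)=\max\{x_4-\rho(\bar x),0\}$. Only cones $\sigma$ in the graph of $\rho$ can contribute to $c_2$. Let $\R_+^I$ be the smallest coordinate cone that contains $\bar\sigma$.

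Suppose first that $\rho$ is not identically zero on $\bar\sigma$. Then $\sigma$ contributes only if $\dim\sigma=|I|$, as a wall of $\R_+^{I\cup\{4\}}$. Let $r_\sigma$ be the least common denominator of the coefficients of the linear form $\rho|_{\bar\sigma}$ on $\R^I$. The primitive equation of $\sigma$ is $r_\sigma(x_4-\rho)=0$. Hence $\kappa_\sigma$, computed for $\varphi$, is $-1/r_\sigma$, and $V(\sigma)=V(\bar\sigma)/r_\sigma$. The contribution is $(-1)^{|I|}V(\bar\sigma)/r_\sigma^2$.

Suppose now that $\rho=0$ on $\bar\sigma$. Since $\varphi$ vanishes on $x_4=0$, the cone contributes nothing as a wall. If $\dim\sigma=|I|$ it contributes through $\partial_4\varphi=1$, and we find the same expression with $r_\sigma=1$. Therefore
\[
c_2=\sum_{I\subseteq\{1,2,3\}}(-1)^{|I|}\sum_{\bar\sigma\subseteq\R^I_+,\ \dim\bar\sigma=|I|}\frac{V(\bar\sigma)}{r_\sigma^2}.
\]
Here $V(\bar\sigma)$ is the absolute value of the determinant of the projected generators, and $r_\sigma$ is read from \eqref{rho}. The terms are as follows:
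\[
\begin{array}{c|l|l}
|I| & \sigma & V(\bar\sigma)/r_\sigma^2\\\hline
0 & \{0\} & 1\\
1 & X,\ Y,\ Z & 7,\ 7,\ M\\
2 & XP,\ PY,\ YQ,\ QZ,\ ZR,\ RX & 7,\ 21,\ 7,\ 5M/5^2,\ M,\ 42\\
3 & PQR,\ XPR,\ YPQ,\ QRZ & 91/13^2,\ 42,\ 21,\ 5M/5^2
\end{array}
\]
All but two of them cancel, and $c_2=1-91/169=6/13$.
\end{proof}

\subsection{The counterexamples}
Take $M=N\neq7$, so that $a=b\neq0$. Then $\nu_{N,N}$ is the Newton function of $f_N$ at the origin if $N\geq8$, and at infinity if $N\leq6$. The facets of $\Gamma$ are those of Table \ref{tab}.

The first relation in \eqref{rel} is the only one among the exponents of $F$, and it involves all five. Hence on every face other than the first facet the exponents are linearly independent, and there are no critical points in the torus. At a critical point of $F$, the equations $z_j\,\partial F/\partial z_j=0$ give
\[
(z^P,z^R,z^Y,z^Q,z^X)=c\,(2,1,4,-6,-1)
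\]
for some $c\in\C$. The identity $(z^P)^2z^R(z^Y)^4=(z^Q)^6z^X$ becomes $2^{10}c^7=-6^6c^7$. So $c=0$ and $z_1=z_2=0$. Thus $f_N$ is non-degenerate, and its critical points are isolated by \cite{Ko}. Theorem \ref{formula} and Lemma \ref{compute} give $\mu=90N+666$ and
\begin{equation}\label{value}
S(f_N)=\frac{\mu}{12}\cdot\frac{20}7+\frac1{13}\Big(\frac17-\frac1N\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{known}, $\alpha_1=4/7$ and $\alpha_\mu=24/7$, so \eqref{value} is the required formula. Adding the square of a new variable preserves non-degeneracy and, by Lemma \ref{known}$(iii)$, shifts the spectrum by $1/2$. Neither side of \eqref{H} changes, and this gives every $n\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By Lemma \ref{known}, $\alpha_\mu-\alpha_1\geq20/7$, while the last term in \eqref{value} is now negative. For $n>4$ add squares as above.
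\end{proof}

\section{Proof of Theorem \ref{three}}\label{s6}

We write $D(\nu)$ as a non-negative sum over the triangles of $\Gamma$ minus a sum over the edges, and we compare the two sums on each level of $h$.

\subsection{Triangles and edges}
If a permutation of $(1,1,0)$ is a vertex of $\Gamma$, the Hessian of $f$ has rank at least two. Then $f$ is of type $A_k$, and Theorem \ref{qh} applies. We exclude this case.

Triangulate $\Gamma$ without new vertices, and identify each simplex with the cone over it. We may assume that there is more than one triangle, since otherwise $D(\nu)=0$. On a triangle $T$ write $\nu(x)=w_T\cdot x$. By concavity the entries of $w_T$ are positive, so $\nu$ increases strictly in each variable, and
\[
h_T=w_T\cdot\one-\nu(\one)\geq0.
\]
For a vertex $p$ let $g_p$ be the greatest common divisor of its coordinates. Then $V(p)=g_p$, $V(pqr)=|\det(p,q,r)|$, and $V(pq)$ is the greatest common divisor of the entries of $p\times q$, a multiple of $g_pg_q$.

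A vertex or an edge is \emph{outer} if it lies in a coordinate plane, and \emph{inner} otherwise. A \emph{chord} is an inner edge with two outer ends. For an inner edge $\tau=pq$ put $A(\tau)=|\det(\one,p,q)|$ and, if $p$ is outer,
\[
\eta(p,q)=\min\{q_j:p_j=0\}\geq1.
\]

Let $a_je_j$ be the vertices on the axes. Choose a triangle $T_j$ whose cone contains $a_je_j+\varepsilon\one$ for all small $\varepsilon>0$, and set
\[
W(T)=V(T)-\sum_{\tau\text{ outer edge of }T}V(\tau)+\sum_{j:\,T_j=T}a_j.
\]
Then $\mu=\sum_TW(T)-1$. The integers $W(T)$ are non-negative. Indeed, if $T$ has exactly one outer edge $\tau$, say in $x_3=0$, and $q$ is the opposite vertex, then $V(T)-V(\tau)=V(\tau)(q_3-1)$. If it has two, its vertices are, say, $a_1e_1$, $(p_1,p_2,0)$, $(r_1,0,r_3)$; then $T=T_1$ and $W(T)\geq a_1(p_2-1)(r_3-1)$.

Finally, fix a triangle $T^*$ whose cone contains $\one$, and a generic point $x^*$ of this cone. For an inner edge $\tau=pq$, let $G(\tau)$ be the sum of $|(p\times q)_j|$ over those $j$ for which the ray $x^*+\R_+e_j$ crosses $\tau$. Put
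\[
\Lambda(\tau)=g_p^2\,\eta(p,q)+g_q^2\,\eta(q,p)-V(\tau)^2-G(\tau),
\]
where the first term is omitted if $p$ is inner, and the second if $q$ is inner.

\begin{lemma}\label{D3}
We have
\[
D(\nu)=\sum_TW(T)h_T-\sum_{\tau\text{ inner}}\frac{\kappa_\tau}{V(\tau)}\Lambda(\tau).
\]
Moreover, $\Lambda(\tau)\leq0$ if $A(\tau)=0$.
\end{lemma}

\begin{proof}
Across an inner edge $\tau=pq$ the gradient of $\nu$ jumps by $\pm\kappa_\tau(p\times q)/V(\tau)$. We go through the terms of Definition \ref{defD}. Inside $T$ and inside its outer edges, $h=h_T$. The terms $V(\tau)^2$ come from $K_{\{1,2,3\}}$.

Let $p=(p_1,p_2,0)$ be a vertex off the axes. The first two entries of $p\times q$ form $g_pq_3$ times a primitive vector. Adding the jumps around $p$, we see that the term of $p$ in $K_{\{1,2\}}$ is $\sum\kappa_\tau g_p^2\,\eta(p,q)/V(\tau)$, the sum being over the inner edges $\tau=pq$.

Let $p=a_1e_1$. To reach $\partial_2\nu(p)$ from the second entry of $w_{T_1}$, one crosses the edges $pq$ between $T_1$ and the plane $x_3=0$. They have $q_3\leq q_2$, and each lowers this entry by $\kappa_\tau a_1q_3/V(\tau)$. The other edges at $p$ play the same role for $\partial_3\nu(p)$. Thus
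\[
a_1h(p)=a_1h_{T_1}-\sum_{\tau=pq\text{ inner}}\kappa_\tau g_p^2\,\eta(p,q)/V(\tau).
\]

Along $x^*+\R_+e_j$ the slope of $\nu$ decreases from the $j$-th entry of $w_{T^*}$ to $\nu(e_j)$. Summing over $j$ gives $-h(0)=\sum_\tau\kappa_\tau G(\tau)/V(\tau)$. This proves the formula.

Suppose that $A(\tau)=0$. The entries of $p\times q$ add up to zero, so any two of them have greatest common divisor $V(\tau)$. Hence $g_p\,\eta(p,q)=V(\tau)$ at an outer end $p$. Since $g_p\leq V(\tau)$, this suffices unless $\tau$ is a chord. The plane of a chord separates $x^*$ strictly from some $e_j$, so that $G(\tau)\geq V(\tau)$, and $\Lambda(\tau)\leq V(\tau)(g_p+g_q-g_pg_q-1)\leq0$.
\end{proof}

If $A(\tau)>0$, the \emph{far side} of the plane of $\tau$ is the one that does not contain $\one$. If $T'$ is the triangle adjacent to $\tau$ on the far side and $T$ is the other one, then
\begin{equation}\label{jump}
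h_{T'}-h_T=\kappa_\tau A(\tau)/V(\tau)\geq0.
\end{equation}
If $A(\tau)=0$ the two values coincide. When $A(pq)>0$ and $p$ is outer, we set
\[
\Psi(p,q)=\frac{g_p^2\,(\eta(p,q)-1)}{A(pq)}\geq0.
\]

\subsection{Chords}
Let $\tau=pr$ be a chord with $A(\tau)>0$, and let $\mathcal R(\tau)$ be the set of all triangles on its far side. After a permutation of the coordinates,
\[
p=(p_1,p_2,0),\qquad r=(r_1,0,r_3),\qquad p_2,r_3\geq1,
\]
and, if $\mathcal C$ is the cone spanned by $e_1,p,r$, one of the following holds.
\begin{enumerate}
\item[(I)] $p_1/p_2+r_1/r_3>1$, and $\mathcal R(\tau)$ fills $\mathcal C$.
\item[(II)] $p_1/p_2+r_1/r_3<1$, $p_1,r_1\geq1$, and $\mathcal R(\tau)$ fills the complement of $\mathcal C$.
\end{enumerate}
(If an end of $\tau$ is on an axis, both sides have the shape of $\mathcal C$, and we choose the permutation that gives (I).) In both cases $\eta(p,r)=r_3$ and $\eta(r,p)=p_2$. We call $\tau$ \emph{thin} if it is of type (I) and $\min\{p_2,r_3\}=1$, and \emph{thick} otherwise.

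\begin{lemma}\label{chord}
If $\tau$ is thin, then $\Lambda(\tau)\leq0$. If $\tau$ is thick, then
\[
\max\Big\{\frac{\Lambda(\tau)}{A(\tau)},\ \Psi(p,r)+\Psi(r,p)\Big\}\leq\sum_{T\in\mathcal R(\tau)}W(T).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be thin, say with $r_3=1$. Then $g_r=1$. The ray $x^*+\R_+e_1$ crosses $\tau$, so $G(\tau)\geq p_2$ and $\Lambda(\tau)\leq g_p^2-V(\tau)^2\leq0$.

Let $\tau$ be thick, and call $\mathcal W$ the right-hand side. By symmetry assume $g_p\geq g_r$. Since $A(\tau)\geq g_pg_r$ and $V(\tau)\geq g_p$, the left-hand side is at most
\[
\theta=\frac{g_p}{g_r}(r_3-1)+\frac{g_r}{g_p}p_2.
\]
The projection $\pi(x)=(x_2,x_3)$ is injective on $\Gamma$. It maps $\Gamma\cap\mathcal C$ onto the triangle with vertices $(0,0)$, $(p_2,0)$, $(0,r_3)$.

\emph{Type} (I). Here $p_2,r_3\geq2$, hence $\max\{p_1,r_1\}\geq2$. The first entry of $w_T$ is thus less than $1/2$ for the triangle of $\mathcal R(\tau)$ adjacent to $\tau$. The same holds for all $T\in\mathcal R(\tau)$, because $\partial_1\nu$ does not increase in the direction $e_1$. Let $W'(T)$ be twice the area of $\pi(T)$, minus the lengths of the projections of the outer edges of $T$, plus $1$ if $T=T_1$. Dividing $W'(T)$ by the first entry of $w_T$ gives $W(T)$, apart from possible terms $a_2$, $a_3$. As before $W'(T)\geq0$, and the sum of these numbers is $(p_2-1)(r_3-1)>0$. Since $\mathcal W$ is an integer,
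\[
\mathcal W\geq2(p_2-1)(r_3-1)+1.
\]
If $g_p/g_r\leq p_2-1$, then $\theta\leq(p_2-1)(r_3-1)+p_2\leq\mathcal W$. Otherwise $g_p=p_2$ and $g_r=1$, and $\theta=p_2(r_3-1)+1\leq\mathcal W$.

\emph{Type} (II). Here $g_p\leq p_1<p_2$, so that $\theta\leq(p_2-1)(r_3-1)+p_2\leq p_2r_3$. For a large integer $N$, let $\mathcal P$ be the Newton polyhedron generated by $Ne_1$ and the vertices of $\mathcal R(\tau)$. Its compact boundary consists of $\mathcal R(\tau)$ and the triangle with vertices $Ne_1,p,r$. Its Milnor number is therefore
\[
\mathcal W+N(p_2-1)(r_3-1)-1.
\]
By the injectivity of $\pi$, every vertex $q\neq p,r$ of $\mathcal R(\tau)$ satisfies $q_2/p_2+q_3/r_3>1$. Hence $\mathcal P$ is contained in the Newton polyhedron $\mathcal P'$ generated by
\[
Ne_1,\qquad p'=(1,p_2,0),\qquad r'=(1,0,r_3),\qquad\Gamma_0=\Gamma\cap\{x_1=0\}.
\]
Let $q$ be a vertex of $\Gamma_0$ that minimizes $q_2/p_2+q_3/r_3$. For large $N$, the compact boundary of $\mathcal P'$ consists of the triangles $(Ne_1)p'r'$ and $p'r'q$, and of triangles that join the edges of $\Gamma_0$ to $p'$ or $r'$. These last have height one over $x_1=0$, so their volumes cancel those of the edges of $\Gamma_0$. The edges from $p'$ to $a_2e_2$ and from $r'$ to $a_3e_3$ cancel $a_2$ and $a_3$. The Milnor number of $\mathcal P'$ is thus
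\[
(q_2r_3+q_3p_2)+N(p_2-1)(r_3-1)-1.
\]
By Lemma \ref{known}$(v)$, $\mathcal W\geq q_2r_3+q_3p_2>p_2r_3\geq\theta$.
\end{proof}

\subsection{The levels of $h$}

\begin{proof}[Proof of Theorem \ref{three}]
Given $\lambda>0$, call $T$ \emph{high} if $h_T>\lambda$, and \emph{low} otherwise. Call an edge \emph{separating} if it lies between a high and a low triangle. Such an edge has $A(\tau)>0$, and the high triangle is on its far side. We claim that
\begin{equation}\label{level}
\sum_{\tau\text{ separating}}\frac{\Lambda(\tau)}{A(\tau)}\leq\sum_{T\text{ high}}W(T).
\end{equation}
Integrating over $\lambda>0$ and using \eqref{jump} and Lemma \ref{D3}, one obtains $D(\nu)\geq0$, which is the theorem. In proving \eqref{level} we may ignore thin chords and edges with two inner ends, since they have $\Lambda\leq0$.

\emph{Step 1: chains.} Let $pq^1$ be a separating edge with $p$ outer and $q^1$ inner. Its term in \eqref{level} is at most $\Psi(p,q^1)$. Number the coordinates so that $p_3=0$ and $\eta(p,q^1)=q^1_3$. Put $u(x)=\pm\det(\one,p,x)/g_p$, with the sign that makes $u(q^1)>0$. The map $x\mapsto(u(x),x_3)$ sends $\Z^3$ onto $\Z^2$, $p$ to $(0,0)$, and $\one$ to $(0,1)$.

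Turn around $p$ from $q^1$ towards the far side, and list the neighbours $q^1,q^2,\dots$ of $p$ up to the first outer one, $q^{l+1}=r$. Their images $(u_i,v_i)$ have $u_i\geq1$ and decreasing slopes $v_i/u_i$. The triangles $T^i=pq^iq^{i+1}$, $1\leq i\leq l$, form the \emph{chain} of $pq^1$, and $pr$ is its \emph{last edge}. By \eqref{jump} these triangles are high. We have $V(T^i)=g_p\delta_i$ with $\delta_i=v_iu_{i+1}-v_{i+1}u_i\geq1$.

For $i\leq l$ put $\psi_i=\Psi(p,q^i)=g_p(v_i-1)/u_i$. Put $\psi_{l+1}=\Psi(p,r)$ if $pr$ is a thick chord, and $\psi_{l+1}=0$ otherwise. We split $\psi_1$ by charging $\psi_i-\psi_{i+1}$ to $T^i$ and $\psi_{l+1}$ to the last edge.

\emph{Step 2: the size of a charge.} We show that
\begin{equation}\label{charge}
\psi_i-\psi_{i+1}\leq\frac{W(T^i)}{\min\{2,u_{i+1}\}}.
\end{equation}
Suppose first that $pq^{i+1}$ is inner and $\psi_{i+1}=\Psi(p,q^{i+1})$. Then $T^i$ has no outer edges, so $W(T^i)\geq g_p\delta_i$, and
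\[
\psi_i-\psi_{i+1}=g_p\frac{\delta_i+u_i-u_{i+1}}{u_iu_{i+1}}\leq\frac{g_p\delta_i}{u_{i+1}}.
\]
If $i=l$ and $pr$ is outer, then $W(T^l)\geq g_pu_{l+1}(v_l-1)\geq u_{l+1}\psi_l$.

In the remaining case $i=l$, and $pr$ is a thin chord with $\Psi(p,r)\neq0$. We may then write $p=(p_1,1,0)$ and $r=(r_1,0,r_3)$. Here $p_1\geq2$, because $f$ is singular and $p\neq(1,1,0)$. Thus $g_p=1$ and $u_{l+1}=(p_1-1)r_3+r_1\geq v_{l+1}$, so that
\[
\psi_l=\frac1{u_l}\Big(\frac{\delta_l}{u_{l+1}}-1\Big)+\frac{v_{l+1}}{u_{l+1}}\leq\max\Big\{\frac{\delta_l}{u_{l+1}},1\Big\}.
\]
The vector $V(T^l)w_{T^l}$ has positive integer entries, and $w_{T^l}\cdot p=1$. Hence $W(T^l)\geq\delta_l\geq p_1+1>2$, and \eqref{charge} follows.

\emph{Step 3: no triangle is charged more than its weight.} Two chains around the same vertex $p$ lie on opposite sides of the plane spanned by $p$ and $\one$, since by \eqref{jump} each side contains at most one separating edge at $p$. So they are disjoint. Every triangle of a chain has an inner vertex. Hence a triangle that is charged more than once is charged exactly twice, and has the form $T=pqr$, with $q$ inner, and with chains around $p$ and $r$ that enter through $pq$ and $rq$.

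Then $T$ is on the far side of both $pq$ and $rq$. This means that $q=c_1p+c_2r+c_3\one$ with $c_1,c_2,c_3>0$. With the function $u$ of the chain around $p$, we have $u(q)=c_2u(r)$. If $u(r)=1$, then $c_2\geq1$, and all the coordinates of $q$ exceed those of $r$. This contradicts $\nu(q)=\nu(r)$. Hence $u(r)\geq2$, and by \eqref{charge} the charge is at most $W(T)/2$. The same holds for the chain around $r$.

\emph{Step 4: thick chords.} Let $\mathcal E$ be the set of thick chords that are separating or are the last edge of a chain. A last edge in $\mathcal E$ lies between two high triangles, so it is not separating, and it is charged at most once from each end. By Lemma \ref{chord}, the total amount that belongs to $\tau\in\mathcal E$ is at most $\sum_{T\in\mathcal R(\tau)}W(T)$.

All the triangles of $\mathcal R(\tau)$ are high. Indeed, the segment from $\one$ to a generic point of one of them passes through the high triangle adjacent to $\tau$ on the far side, and by \eqref{jump} $h$ does not decrease along this segment.

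No triangle of a chain is in $\mathcal R(\tau)$. Indeed, a chain is entered from a low triangle, which is outside $\mathcal R(\tau)$, and it crosses only edges with an inner end, hence never $\tau$.

Finally, the sets $\mathcal R(\tau)$ with $\tau\in\mathcal E$ are disjoint. Chords do not cross, and their far sides avoid $\one$, so two such sets are disjoint or nested. If $\mathcal R(\tau')\subsetneq\mathcal R(\tau)$, both triangles adjacent to $\tau'$ are in $\mathcal R(\tau)$. But one of them is low or belongs to a chain, which we have just excluded.

Thus the left-hand side of \eqref{level} is bounded by the sum of $W(T)$ over a set of distinct high triangles. Since $W\geq0$, this proves \eqref{level}.
\end{proof}

\section{Appendix A: Some known facts on the spectrum}

\begin{lemma}\label{known}
$(i)$ For a germ or a tame polynomial, $\alpha_i+\alpha_{\mu+1-i}=n$.

$(ii)$ Let $f$ be semi-quasi-homogeneous with weights $w_1,\dots,w_n$, that is, the sum of an isolated singularity of weighted degree one and of terms of higher degree. Then
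\[
\sum_it^{\alpha_i}=\prod_{j=1}^n\frac{t^{w_j}-t}{1-t^{w_j}}.
\]

$(iii)$ Let $f$ be a non-degenerate germ or polynomial. Its spectral numbers are the jumps of the filtration of the Jacobian algebra obtained by giving $z^m$ the degree $\nu(m+\one)$. This filtration is decreasing for germs and increasing for polynomials. For $0<t<1$,
\[
\sum_it^{\alpha_i}=\sum_{I\subseteq\{1,\dots,n\}}(-1)^{n-|I|}(1-t)^{|I|}\sum_{m\in\Z^n\cap\R_+^I}t^{\nu(m)}.
\]

$(iv)$ In $(iii)$, $\alpha_1=\nu(\one)$ for germs, and $\alpha_1\leq\nu(\one)$ for polynomials with $\mu\geq1$.

$(v)$ If $f$ and $f'$ are non-degenerate germs with Newton polyhedra $\mathcal P\subseteq\mathcal P'$, then the Milnor number of $f$ is at least that of $f'$.
\end{lemma}

\begin{proof}
For $(i)$ see \cite{St77,Sab}, and for $(ii)$ see \cite{St77,Va}. Part $(iii)$ was conjectured for germs in \cite{St77} and proved in \cite{Sa88,VK}; for polynomials see \cite{Sab,MT}. The formula is often written as an alternating sum over the cones of the fan. Our form is obtained by grouping the cones according to the smallest $\R^I_+$ that contains them.

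For $(iv)$, the class of $1$ is not zero and has degree $\nu(\one)$. For a germ all the other monomials have larger degree and lie in the maximal ideal. Part $(v)$ follows from Kouchnirenko's theorem \cite{Ko} and the semicontinuity of the Milnor number, applied to a generic small perturbation of $f$ with Newton polyhedron $\mathcal P'$.
\end{proof}

\section{Appendix B: The counterexample as a Yomdin singularity}

We describe the whole spectrum of the germ $f_N$, $N\geq8$, without Newton polyhedra. This is not needed above, but it gives an independent check of \eqref{value}.

We saw in Section \ref{s5} that a critical point of $F$ has $z_1=z_2=0$, and then $\partial F/\partial z_1=z_3^6$. So the only singular point of the surface $F=0$ is $[0:0:0:1]$. It is semi-quasi-homogeneous with weights $(25,16,11)/91$. Let $\beta_1,\dots,\beta_{90}$ be its spectrum, and let $\gamma_j$ be the fractional part of $-7\beta_j$.

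The spectrum of $F+\ell^N$, for a general linear form $\ell$, is given by a formula of Steenbrink and Saito \cite{St89,Sa91}. This germ is joined to $f_N$ by a family with constant Milnor number, so it has the same spectrum \cite{Va}. The formula reads
\[
\sum_it^{\alpha_i}=\Big(\frac{t^{1/7}-t}{1-t^{1/7}}\Big)^4+(1-t)\sum_{j=1}^{90}t^{\beta_j}\Big(\frac{t^{\gamma_j/N}}{1-t^{1/N}}-\frac{t^{\gamma_j/7}}{1-t^{1/7}}\Big).
\]
Since $\beta_1=52/91=4/7$, the least exponent is $4/7$. By \eqref{gen}, \eqref{moments} and Theorem \ref{qh},
\[
S(f_N)=\frac{1296+90(N-7)}{12}\cdot\frac{20}7+2\Big(\frac1N-\frac17\Big)\sum_{j=1}^{90}B_2(\gamma_j).
\]
By Lemma \ref{known}$(ii)$, the sum $\sum_je^{2\pi ik\gamma_j}$ equals $90$ if $13$ divides $k$, and $-1$ otherwise. Hence \eqref{B2} gives
\[
\sum_{j=1}^{90}B_2(\gamma_j)=\frac1{12}\Big(\frac{91}{13^2}-1\Big)=-\frac1{26},
\]
in agreement with \eqref{value}.

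\begin{thebibliography}{99}

\bibitem{BS} V.~Batyrev and K.~Schaller. Stringy Chern classes of singular toric varieties and their applications. \emph{Commun. Number Theory Phys.}, 11, 2017.

\bibitem{BCGGM} L.~Brandolini, L.~Colzani, B.~Gariboldi, G.~Gigante, and A.~Monguzzi. Euler--MacLaurin summation formula on polytopes and expansions in multivariate Bernoulli polynomials. \emph{arXiv preprint}, March 2022.

\bibitem{Br1} T.~Br\'elivet. Variance of the spectral numbers and Newton polygons. \emph{Bull. Sci. Math.}, 126, 2002.

\bibitem{Br2} T.~Br\'elivet. The Hertling conjecture in dimension 2. \emph{arXiv preprint}, 2004.

\bibitem{BH} T.~Br\'elivet and C.~Hertling. Bernoulli moments of spectral numbers and Hodge numbers. \emph{J. Singul.}, 20, 2020.

\bibitem{Di} A.~Dimca. Monodromy and Hodge theory of regular functions. In \emph{New developments in singularity theory (Cambridge, 2000)}. Kluwer, 2001.

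\bibitem{Do} A.~Douai. Global spectra, polytopes and stacky invariants. \emph{Math. Z.}, 288, 2018.

\bibitem{He} C.~Hertling. Frobenius manifolds and variance of the spectral numbers. In \emph{New developments in singularity theory (Cambridge, 2000)}. Kluwer, 2001.

\bibitem{KN} D.~Kerner and A.~N\'emethi. Durfee-type bound for some non-degenerate complete intersection singularities. \emph{Math. Z.}, 285, 2017.

\bibitem{Ko} A.~G. Kouchnirenko. Poly\`edres de Newton et nombres de Milnor. \emph{Invent. Math.}, 32, 1976.

\bibitem{LW} A.~Libgober and J.~Wood. Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types. \emph{J. Differential Geom.}, 32, 1990.

\bibitem{MT} Y.~Matsui and K.~Takeuchi. Monodromy at infinity of polynomial maps and Newton polyhedra (with an appendix by C.~Sabbah). \emph{Int. Math. Res. Not.}, 2013.

\bibitem{Sab} C.~Sabbah. Hypergeometric periods for a tame polynomial. \emph{Port. Math.}, 63, 2006.

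\bibitem{Sa88} M.~Saito. Exponents and Newton polyhedra of isolated hypersurface singularities. \emph{Math. Ann.}, 281, 1988.

\bibitem{Sa91} M.~Saito. On Steenbrink's conjecture. \emph{Math. Ann.}, 289, 1991.

\bibitem{Sa00} M.~Saito. Exponents of an irreducible plane curve singularity. \emph{arXiv preprint}, 2000.

\bibitem{St77} J.~H.~M. Steenbrink. Mixed Hodge structure on the vanishing cohomology. In \emph{Real and complex singularities (Oslo, 1976)}. Sijthoff and Noordhoff, 1977.

\bibitem{St89} J.~H.~M. Steenbrink. The spectrum of hypersurface singularities. \emph{Ast\'erisque}, 179--180, 1989.

\bibitem{Va} A.~N. Varchenko. The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$. \emph{Funct. Anal. Appl.}, 16, 1982.

\bibitem{VK} A.~N. Varchenko and A.~G. Khovanskii. Asymptotics of integrals over vanishing cycles and the Newton polyhedron. \emph{Soviet Math. Dokl.}, 32, 1985.

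\end{thebibliography}
\end{document}
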